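\documentclass[a4paper]{article}
\usepackage[left=25truemm,right=25truemm,top=30truemm,bottom=30truemm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{notation}[theorem]{Notation}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\sw}{\operatorname{sw}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\im}{\operatorname{Im}}

\title{Lorentzian Lattices and Diffeomorphisms of $4$-Manifolds:\\
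Limits of Salem Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove an analog of Elkies' theorem on characteristic vectors for hyperbolic
isometries of unimodular Lorentzian lattices. We deduce that the conjectures of
Lehmer and Boyd hold for the Salem numbers defined by diffeomorphisms of closed
$4$-manifolds with $b^+=1$: these numbers are bounded away from $1$, and all their
accumulation points are Pisot numbers.
\end{abstract}

\section{Introduction}
Let $X$ be a closed, connected, oriented smooth $4$-manifold with $b^+(X)=1$, and let
$\varphi$ be an orientation-preserving diffeomorphism of $X$. The spectral radius
$\lambda(\varphi)$ of $\varphi^*$ on $H^2(X,\bR)$ is either $1$ or a Salem number
(see \S\ref{ss:hyp}). How small can this Salem number be, and where can such numbers
accumulate when $X$ and $\varphi$ vary?

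For the set of all Salem numbers both questions are open. Lehmer's problem
\cite{Le33} leads to the conjecture that Salem numbers are bounded away from $1$.
Boyd \cite{Bo77} conjectured, more precisely, that each of their accumulation points
is a Pisot number. Boyd's conjecture is known for certain families, for instance for
the Salem numbers of graphs, by work of McKee and Smyth \cite{MS05}.

If $\varphi$ is only required to be a homeomorphism, topology is of little help.
The characteristic polynomials of isometries of even unimodular lattices have been
studied by Gross and McMullen \cite{GM02}, Bayer-Fluckiger and Taelman \cite{BT20},
and Takada \cite{Ta23}. By \cite[\S6.3]{Ta23}, for every Salem polynomial $S(T)$ of
degree $d\equiv 0 \bmod 8$, the even unimodular lattice of signature $(1,d+1)$ has an
isometry with characteristic polynomial $(T^2-1)S(T)$. After adding a summand
$\langle-1\rangle$, Freedman's theorem \cite{Fr82} realizes this isometry by a
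homeomorphism of $\bC\bP^2\#(d+2)\overline{\bC\bP}{}^2$. So the topological form of
our questions contains the two conjectures for all Salem numbers of degree divisible
by $8$.

Much more is known for holomorphic maps. McMullen \cite{Mc02,Mc07} proved that the
entropy of an automorphism of a compact complex surface is either zero or at least
the logarithm of Lehmer's number $1.17628\ldots$. Blanc and Cantat \cite{BC16} showed
that the dynamical degrees of birational maps of complex projective surfaces form a
closed, well-ordered set. In these results the case of unbounded degree is that of
rational surfaces, and McMullen's bound comes from an explicit Coxeter group acting on
their cohomology. Friedman and Morgan \cite{FM88} gave a similar description for the
diffeomorphisms of a rational surface with its standard smooth structure.

This article treats all smooth structures on all $4$-manifolds with $b^+=1$.
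Let $\cS$ be the set of the numbers $\lambda(\varphi)>1$, where $(X,\varphi)$ ranges
over all pairs as above. We make no assumption on the fundamental group of $X$, on its
Seiberg--Witten invariants, or on the existence of a complex or symplectic structure.

\begin{theorem}\label{th:main}
Every accumulation point of $\cS$ in $\bR$ is a Pisot number.
\end{theorem}

Let $\theta_0=1.32471\ldots$ be the real root of $T^3-T-1$.

\begin{corollary}\label{co:gap}
The least accumulation point of $\cS$ is $\theta_0$. In particular, there is an
absolute constant $\lambda_0>1$ such that $\lambda(\varphi)=1$ or
$\lambda(\varphi)\geq\lambda_0$ for every pair $(X,\varphi)$.
\end{corollary}

In the second case the topological entropy of $\varphi$ is at least $\log\lambda_0$,
by Yomdin's theorem \cite{Yo87}. We do not compute $\lambda_0$, and we do not know
whether the least element of $\cS$ is Lehmer's number.

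Theorem \ref{th:main} rests on a statement about lattices. Let $\Lambda$ be a
unimodular lattice of signature $(n-1,1)$, and let $g$ be an isometry of $\Lambda$
with an eigenvalue $\lambda>1$. Let $\Pi\subset\Lambda\otimes\bR$ be the plane spanned
by the eigenvectors for $\lambda$ and $\lambda^{-1}$, and write $x_\Pi$ for the
orthogonal projection of $x$ to $\Pi$. Consider the condition
\begin{equation}\label{eq:wall}
\text{every characteristic vector $c\in\Lambda$ with $c_\Pi^2>0$ satisfies
$c^2\geq n-2$.}\tag{Wall}
\end{equation}
It says that the axis of $g$ in hyperbolic space crosses none of the hyperplanes
$c^\perp$ with $c$ characteristic and $c^2<n-2$. The Seiberg--Witten wall crossing
formula shows that isometries coming from diffeomorphisms satisfy \eqref{eq:wall},
once the sign of the intersection form is reversed. The use of walls to constrain
diffeomorphisms goes back to Donaldson \cite{Do87} and to \cite{FM88}, and
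\eqref{eq:wall} resembles McMullen's positivity condition for K3 surfaces \cite{Mc16}.

Elkies \cite{El95a} proved that a positive definite unimodular lattice of rank $n$
without characteristic vectors of norm less than $n$ is spanned by vectors of norm $1$.
This is the arithmetic step in the Seiberg--Witten proof of Donaldson's
diagonalization theorem. We show that \eqref{eq:wall} also produces vectors of norm $1$.

\begin{theorem}\label{th:lattice}
For every $R>1$ there is a constant $C$ with the following property.
Let $g$ be an isometry as above with the condition \eqref{eq:wall}. If
$\lambda\leq R$ and the degree $d$ of $\lambda$ is at least $C$, then there is a vector
$e\in\Lambda$ such that $e^2=1$ and $0<|e_\Pi^2|\leq C/\sqrt d$.
\end{theorem}

Elkies' argument uses a holomorphic theta series, which a Lorentzian lattice does not
have, and \eqref{eq:wall} says nothing about the vectors with $c_\Pi^2\leq0$.
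We proceed in two steps. First we find a lattice vector of length $o(\sqrt n)$ which is
not orthogonal to $\Pi$, by refining Magazinov's inequality \cite{Ma20} for the
covering radius. With this vector and its images under $g$, any short characteristic
vector can be moved into the region $c_\Pi^2>0$ at a small cost. Then we pass to the
definite lattice attached to a short isotropic vector. At this point we use the recent
theorem of Meng and Popa \cite{MP26} on multiplicities of theta divisors.
\smallskip

The article is arranged as follows. In \S\ref{sec:prelim} we fix notation for lattices
and their isometries. In \S\ref{sec:definite} we prove three estimates for definite
lattices, and in \S\ref{sec:lorentz} we use them to prove Theorem \ref{th:lattice}.
Pisot numbers enter in \S\ref{sec:pisot}. Gauge theory is needed only in
\S\ref{sec:diffeo}, where we prove Theorem \ref{th:main} and Corollary \ref{co:gap}.

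\section{Lattices and isometries}\label{sec:prelim}

\subsection{Lattices}\label{ss:lattices}
A \textit{unimodular lattice} is a free $\bZ$-module $\Lambda$ of finite rank with an
integral symmetric bilinear form $x\cdot y$ of determinant $\pm1$. We call
$x^2=x\cdot x$ the \textit{norm} of $x$, and we call $x\in\Lambda$ a
\textit{unit vector} if $x^2=1$. A vector $c\in\Lambda$ is \textit{characteristic} if
$c\cdot x\equiv x^2\bmod 2$ for all $x\in\Lambda$. The characteristic vectors form a
coset of $2\Lambda$, and their norms are congruent to $p-q$ modulo $8$, where $(p,q)$
is the signature. In this article \textit{definite} means positive definite, and
\textit{Lorentzian} means of signature $(n-1,1)$. The symbol $\bZ^k$ denotes the
definite lattice with an orthonormal basis.

Let $\Lambda$ be a unimodular Lorentzian lattice of rank $n$, and let $f\in\Lambda$ be
primitive with $f^2=0$. Choose $f'\in\Lambda$ with $f\cdot f'=1$. Then $\Lambda$ is the
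orthogonal sum of $\bZ f+\bZ f'$ and a definite unimodular lattice of rank $n-2$,
which is isomorphic to $(f^\perp\cap\Lambda)/\bZ f$. If $\bar c$ is a characteristic
vector of this definite summand, then
\begin{equation}\label{eq:lift}
\bar c+(f'^2+2j)f\qquad(j\in\bZ)
\end{equation}
is a characteristic vector of $\Lambda$ of norm $\bar c^2$.

\subsection{Hyperbolic isometries}\label{ss:hyp}
A \textit{Pisot number} is a real algebraic integer greater than $1$ all of whose other
conjugates have absolute value less than $1$. A \textit{Salem number} is a real
algebraic integer $\lambda>1$ which is conjugate to $\lambda^{-1}$ and whose remaining
conjugates, if there are any, have absolute value $1$.

Let $\Lambda$ be a unimodular Lorentzian lattice of rank $n$, and put
$V=\Lambda\otimes\bR$. If an isometry $g$ of $\Lambda$ has spectral radius $\lambda>1$,
then exactly two of its eigenvalues lie off the unit circle. They are simple, and they
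equal $\lambda^{\pm1}$ or $-\lambda^{\pm1}$. In the first case we say that $g$ is
\textit{hyperbolic}. Since $\lambda$ is an algebraic unit, it has a conjugate inside
the unit circle, which must be $\lambda^{-1}$. Hence $\lambda$ is a Salem number.

\begin{notation}\label{no:coord}
Let $g$ be hyperbolic. Choose eigenvectors $\xi_\pm\in V$ for $\lambda^{\pm1}$ with
$\xi_+\cdot\xi_-=1$. They have norm $0$ and span $\Pi$, and $W:=\Pi^\perp$ is definite.
For $x\in V$ we write
\[ x=x_+\xi_++x_-\xi_-+x_W\qquad(x_\pm\in\bR,\ x_W\in W), \]
so that $x_\Pi^2=2x_+x_-$. Put $h=(\xi_+-\xi_-)/\sqrt2$ and $v=(\xi_++\xi_-)/\sqrt2$.
Then $h^2=-1$, $v^2=1$ and $h\cdot v=0$. The \textit{length} $|x|$ is the Euclidean norm
defined by
\[ |x|^2=x_+^2+x_-^2+x_W^2=x^2+2(x\cdot h)^2. \]
The linear form $x\mapsto x\cdot y$ has norm $|y|$ with respect to this length.
\end{notation}

For $x\in V$ and $j\in\bZ$ we have
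\begin{equation}\label{eq:orbit}
x\cdot g^jx=x_+x_-(\lambda^j+\lambda^{-j})+x_W\cdot g^jx_W.
\end{equation}

\begin{lemma}\label{lem:basic}
Let $x\in\Lambda$ be nonzero.
\begin{enumerate}
\item If $x\notin W$ then $x_+\neq0$ and $x_-\neq0$.
\item If $x^2=0$ then $|x_+x_-|\geq1/(\lambda+3)$ and $(x\cdot h)^2\geq2/(\lambda+3)$.
\item We have $|x|^2\geq 4/(\lambda+3)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) We have $x_\pm=x\cdot\xi_\mp$, and the two eigenlines are Galois conjugate.
So $x_+=0$ if and only if $x_-=0$.

(ii) Put $\alpha=x_+x_-$. Then $x\notin W$ and $x_W^2=-2\alpha$, so $\alpha<0$ by (i).
By \eqref{eq:orbit} the integer $x\cdot gx$ lies between
$\alpha(\lambda+\lambda^{-1}+2)$ and $\alpha(\lambda+\lambda^{-1}-2)<0$.
Thus $|\alpha|(\lambda+3)\geq1$. Moreover
$(x\cdot h)^2=(x_+-x_-)^2/2\geq2|\alpha|$.

(iii) If $x^2\neq0$ then $|x|^2\geq|x^2|\geq1$. Otherwise apply (ii).
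\end{proof}

\section{Definite lattices}\label{sec:definite}
Let $\Gamma$ be a lattice of full rank in a Euclidean space $E$; it need not be
integral. The \textit{covering radius} $\mu(\Gamma)$ is the maximum of
$\dist(x,\Gamma)$, and the \textit{second moment} $I(\Gamma)$ is the mean of
$\dist(x,\Gamma)^2$ over $E/\Gamma$. Integrals over a torus are always taken with
respect to the Haar probability measure.

\subsection{Theta functions}
Let $L$ be a definite unimodular lattice of rank $r$, with a characteristic vector $w$.
For $a,b\in L\otimes\bR$, $z\in L\otimes\bC$ and $\tau$ in the upper half plane, set
\[ \vartheta_{a,b}(\tau,z)=\sum_{x\in L+a}
\exp\bigl(\pi i\tau x^2+2\pi i\,x\cdot(z+b)\bigr). \]
Write $\doteq$ for equality up to a factor of absolute value $1$ independent of $\tau$
and $z$. Translating $a$ or $b$ by a vector of $L$ changes $\vartheta_{a,b}$ by such a
factor. The definition of $w$ and Poisson summation give
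\begin{equation}\label{eq:theta}
\vartheta_{a,b}(\tau+1,z)\doteq\vartheta_{a,\,a+b+w/2}(\tau,z),\qquad
\vartheta_{a,b}(-1/\tau,z/\tau)\doteq
\tau^{r/2}e^{\pi iz^2/\tau}\,\vartheta_{b,-a}(\tau,z).
\end{equation}
The Dedekind function $\eta$ has no zero, and it satisfies
$|\eta(\tau+1)|=|\eta(\tau)|$, $|\eta(-1/\tau)|=|\tau|^{1/2}|\eta(\tau)|$ and
$\log|\eta(\tau)|=-\pi y/12+O(1)$ for $y=\im\tau\geq1$. We will use the following
principle twice:
\begin{equation}\label{eq:max}
\text{an $\SL_2(\bZ)$-invariant subharmonic function $\not\equiv-\infty$ cannot tend
to $-\infty$ as $y\to\infty$.}\tag{$*$}
\end{equation}
Here the convergence is meant to be uniform in the real part of $\tau$. Indeed, such a
function would attain its maximum on the standard fundamental domain, and so it would be
constant.

The first estimate is a function field case of the comparison between the Faltings
height and the height of a theta divisor, see \cite{Au06,dJS22}. We give a direct proof.

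\begin{proposition}\label{prop:moment}
We have $I(L)\leq r/12$.
\end{proposition}
\begin{proof}
Put
\[ H(\tau)=\iint\log|\vartheta_{a,b}(\tau,0)|\,da\,db-r\log|\eta(\tau)|, \]
where $a$ and $b$ run over $(L\otimes\bR)/L$. The integral is finite, because
$|\vartheta_{a,b}(\tau,0)|=e^{-\pi ya^2}|\vartheta_{0,0}(\tau,\tau a+b)|$ and
$\vartheta_{0,0}(\tau,\cdot)$ is a nonzero entire function. The integrands are
subharmonic in $\tau$ and locally uniformly bounded above, so $H$ is subharmonic.
The substitutions of $(a,b)$ in \eqref{eq:theta} preserve the measure, so $H$ is
$\SL_2(\bZ)$-invariant. For $y\geq1$ we have
\[ |\vartheta_{a,b}(\tau,0)|\leq e^{-\pi(y-1)\dist(a,L)^2}\sum_{x\in L+a}e^{-\pi x^2}, \]
and the last sum is bounded in $a$. Hence $H(\tau)\leq\pi y\,(r/12-I(L))+O(1)$, and
\eqref{eq:max} gives the assertion.
\end{proof}

The second estimate depends on the following theorem.

\begin{theorem}[{Meng--Popa \cite[Theorem D]{MP26}}]\label{th:MP}
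Let $(A,\Theta)$ be an indecomposable principally polarized complex abelian variety of
dimension $r$. Then every point of $\Theta$ has multiplicity at most $(r+1)/2$.
\end{theorem}

We apply it to the situation of Elkies' question on long shadows \cite{El95b}.
For our purpose any constant less than $1$ could replace $5/6$ below.

\begin{proposition}\label{prop:shadow}
If $L$ has no unit vector, then it has a characteristic vector of norm at most $5r/6$.
\end{proposition}
\begin{proof}
A sum of characteristic vectors of the orthogonal summands of $L$ is characteristic.
So we may assume that $L$ is indecomposable and $r\geq2$. Let $s$ be the least norm of a
characteristic vector, and put $\vartheta=\vartheta_{w/2,w/2}$. In both formulas of
\eqref{eq:theta} the theta function on the right-hand side is then $\doteq\vartheta$.

Let $m$ be the least degree in which the Taylor expansion of $\vartheta$ at $z=0$ is not
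identically zero in $\tau$. Evaluating the term of degree $m$ at a suitable point $z_0$,
we get a nonzero holomorphic function $F(\tau)$. Comparing the terms of lowest degree in
\eqref{eq:theta} yields
\[ |F(\tau+1)|=|F(\tau)|,\qquad |F(-1/\tau)|=|\tau|^{r/2+m}|F(\tau)|. \]
Every $x\in L+w/2$ has $x^2\geq s/4$, so $F(\tau)=O(e^{-\pi ys/4})$.
Applying \eqref{eq:max} to $\log|F/\eta^{r+2m}|$, we obtain $3s\leq r+2m$.

Now fix $\tau$ which is not a quadratic number, and put
$A=(L\otimes\bC)/(L+\tau L)$. As $L$ is unimodular, the divisor $\Theta$ of
$\vartheta(\tau,\cdot)$ defines a principal polarization of $A$. We have
$\End(A)=\End(L)$, and the Rosati involution is the adjoint for the form on $L$.
A decomposition of $(A,\Theta)$ would thus give a nontrivial self-adjoint idempotent in
$\End(L)$, and so a decomposition of $L$. Hence $(A,\Theta)$ is indecomposable.
The multiplicity of $\Theta$ at $0$ is at least $m$, so $2m\leq r+1$ by Theorem
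\ref{th:MP}. Therefore $s\leq(2r+1)/3\leq5r/6$.
\end{proof}

\subsection{The covering radius}
Part (i) of the next proposition is Magazinov's theorem \cite{Ma20}. We obtain (ii) by
running his doubling argument with random representatives of a coset in place of the
shortest one.

\begin{proposition}\label{prop:cover}
Let $\Gamma$ be a lattice of full rank in a Euclidean space $(E,\|\cdot\|)$.
\begin{enumerate}
\item We have $\mu(\Gamma)^2\leq3I(\Gamma)$.
\item Let $\Gamma'\subset\Gamma$ be a sublattice of index $2$ such that
$\|x\|^2\geq\nu$ for all $x\in\Gamma\setminus\Gamma'$. Then for $\beta=2^{-k}$,
$k\in\bZ_{\geq0}$, we have
\[ (1-\beta^2)\,\mu(\Gamma)^2\leq3I(\Gamma')-\tfrac34\beta\nu. \]
\end{enumerate}
\end{proposition}
\begin{proof}
For a random vector $Y$ taking finitely many values, put
$\Var Y=\bE\|Y\|^2-\|\bE Y\|^2$. For $0\leq\beta\leq1$ define
\[ F_\beta(x)=\inf_Y\,\bigl(\bE\|Y\|^2-\beta\Var Y\bigr),\qquad
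J(\beta)=\int_{E/\Gamma}F_\beta(x)\,dx, \]
where $Y$ ranges over such random vectors with values in $x+\Gamma$. The function
$F_\beta$ is upper semicontinuous, and $0\leq F_\beta(x)\leq\dist(x,\Gamma)^2$.

Put $\mu=\mu(\Gamma)$ and choose $t\in E$ with $\dist(t,\Gamma)=\mu$. Let $Y$ and $Y'$
be independent, with values in $x+\Gamma$ and $x+t+\Gamma$ respectively.
Then $\|Y'-Y\|\geq\mu$, so the parallelogram law gives
\[ \bE\|Y+Y'\|^2\leq2\,\bE\|Y\|^2+2\,\bE\|Y'\|^2-\mu^2. \]
On the other hand $\Var(Y+Y')=\Var Y+\Var Y'$. For $\beta\leq1/2$ it follows that
\[ F_{2\beta}(2x+t)\leq2F_\beta(x)+2F_\beta(x+t)-\mu^2. \]
The map $x\mapsto2x+t$ preserves the measure on $E/\Gamma$, so
$J(2\beta)\leq4J(\beta)-\mu^2$. Starting from $J(1)\geq0$, we get by induction
\begin{equation}\label{eq:J}
J(\beta)\geq(1-\beta^2)\mu^2/3\qquad\text{for $\beta=2^{-k}$}.
\end{equation}
Since $J(\beta)\leq I(\Gamma)$, letting $k\to\infty$ proves (i).

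For (ii), fix $\gamma\in\Gamma\setminus\Gamma'$. Let $y_1$ and $y_2$ be shortest vectors
of $x+\Gamma'$ and $x+\gamma+\Gamma'$, and let $Y$ take each of these two values with
probability $1/2$. Then $\Var Y=\|y_1-y_2\|^2/4\geq\nu/4$, and hence
\[ F_\beta(x)\leq\tfrac12\dist(x,\Gamma')^2+\tfrac12\dist(x+\gamma,\Gamma')^2
-\tfrac14\beta\nu. \]
Integrating over $E/\Gamma'$ gives $J(\beta)\leq I(\Gamma')-\beta\nu/4$.
Together with \eqref{eq:J}, this is (ii).
\end{proof}

By Propositions \ref{prop:moment} and \ref{prop:cover} (i), a definite unimodular
lattice $L$ of rank $r$ satisfies
\begin{equation}\label{eq:mu}
\mu(L)^2\leq r/4.
\end{equation}

We will also use two standard facts. Let $\Gamma$ be a lattice in an $n$-dimensional
Euclidean space $E$, and suppose that every nonzero vector of its dual lattice has
length at least $\ell$. The first fact is the transference bound
$\mu(\Gamma)\leq n/\ell$, see \cite{Ba93}. The second is concentration of measure.
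The first positive eigenvalue of the Laplacian on $E/\Gamma$ is at least $4\pi^2\ell^2$.
Hence, by the Poincar\'e inequality and the theorem of Gromov and Milman \cite{GM83}
(see also \cite[\S3.1]{Le01}), every $1$-Lipschitz function $F$ on $E/\Gamma$ with mean
$m$ satisfies
\begin{equation}\label{eq:conc}
\int F^2\leq m^2+\ell^{-2},\qquad
\operatorname{meas}\{|F-m|\geq t\}\leq A_0\,e^{-\ell t/A_0}\quad(t>0),
\end{equation}
where $A_0$ is an absolute constant.

\section{Lorentzian lattices}\label{sec:lorentz}
Throughout this section, $\Lambda$ is a unimodular Lorentzian lattice of rank $n$, and
$g$ is a hyperbolic isometry of $\Lambda$ with the condition \eqref{eq:wall}.
We use Notation \ref{no:coord} and put
\[ \nu=\min\{|x|^2\mid x\in\Lambda,\ x\notin W\}. \]

\subsection{Existence of a short vector}

\begin{proposition}\label{prop:short}
For every $\delta>0$ there is $n_0$, depending only on $\delta$, such that
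$\nu\leq\delta n$ whenever $n\geq n_0$.
\end{proposition}
\begin{proof}
We may assume that $\delta\leq1/2$. Fix $\beta=2^{-k}\leq\delta$, and put
$\varepsilon=\beta\delta$ and $K=4/\sqrt\varepsilon$. In this proof all implied constants
depend only on $\delta$. Suppose that $n$ is large and $\nu>\delta n$. Then every nonzero
vector of $\Lambda$ has length at least $1$, since this is clear for those in $W$.

Equip $V$ with the Euclidean norm given by
\[ \|x\|^2=K^2(x_+^2+x_-^2)+x_W^2. \]
The group $\Lambda/(\Lambda\cap W)$ is free and nonzero. So there is a sublattice
$\Gamma'\subset\Lambda$ of index $2$ containing $\Lambda\cap W$. We have
$\|x\|^2>\delta n$ for all $x\in\Lambda\setminus\Gamma'$.
\smallskip

\textit{\textup{Claim:} With respect to $\|\cdot\|$ we have $I(\Gamma')\leq n/12+o(n)$.}

We first compare $\Lambda$ with a definite unimodular lattice. The Euclidean lattice
$(\Lambda,|\cdot|)$ is isometric to its dual, so its covering radius is at most $n$.
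Choose $u\in\Lambda$ with $|u-n^2h|\leq n$. Then $u^2\leq-n^4+2n^3+n^2<0$, and the
hyperplane $u^\perp\subset V$ is definite. For $z\in u^\perp$ we have
$|z\cdot h|\leq|z|/n$, and therefore
\begin{equation}\label{eq:uperp}
|z|\leq(1+1/n)\sqrt{z^2}.
\end{equation}
Let $P:V\to u^\perp$ be the orthogonal projection for the bilinear form. Let $d_0(x)$ be
the distance from $P(x)$ to the lattice $P(\Lambda)$, measured by this form.

By the four square theorem there is $\sigma\in\bZ^4$ with $\sigma^2=-u^2$. Let $f$ be a
primitive vector of $\Lambda\oplus\bZ^4$ proportional to $u+\sigma$, and let $M$ be the
definite unimodular lattice of rank $n+2$ attached to $f$ in \S\ref{ss:lattices}.
The space $M\otimes\bR$ is the orthogonal sum of $u^\perp$ and
$\sigma^\perp\subset\bR^4$, and the projection to the first summand maps $M$ into
$P(\Lambda)$. This projection does not increase distances, and the induced map of tori
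preserves the measure. Proposition \ref{prop:moment} and \eqref{eq:mu} thus give
\begin{equation}\label{eq:d0}
\int_{V/\Gamma'}d_0^2\leq\frac{n+2}{12},\qquad \max d_0^2\leq\frac{n+2}4.
\end{equation}

Let $F(x)$ be the distance from $x$ to $\Gamma'$ for $\|\cdot\|$, and let $m$ be the mean
of $F$. Fix $\gamma\in\Lambda\setminus\Gamma'$. Every $x\in V$ can be written as
\[ x=y+j\gamma+su+z\qquad(y\in\Gamma',\ j\in\{0,1\},\ 0\leq s\leq1,\ z\in u^\perp) \]
with $z^2=d_0(x)^2$. By \eqref{eq:uperp} and \eqref{eq:d0} we have $|z|\leq\sqrt n$.
So the point $q=j\gamma+su+z_\Pi$ belongs to the set
\[ Q=\{j\gamma+su+p\mid j\in\{0,1\},\ 0\leq s\leq1,\ p\in\Pi,\ |p|\leq\sqrt n\}, \]
and $F(x-q)\leq\|z_W\|\leq|z|$. Since $\|u\|=O(n^2)$ and $\dim\Pi=2$, there is a subset
$Q_0\subset Q$ with $O(n^3)$ elements such that every point of $Q$ is within
$\|\cdot\|$-distance $1$ of $Q_0$. Put $G(x)=\min_{q\in Q_0}F(x-q)$. Then
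$G\leq(1+1/n)d_0+1$, and \eqref{eq:d0} implies that
\[ \int G\leq\sqrt{n/12}+O(1). \]

The linear forms which are integral on $\Gamma'$ have the form $x\mapsto x\cdot y$ with
$y\in\frac12\Lambda$. The norm of such a form with respect to $\|\cdot\|$ is at least
$|y|/K$. So \eqref{eq:conc} holds on $V/\Gamma'$ with $\ell=1/(2K)$. Apply it to each of
the $O(n^3)$ functions $F(x-q)$, $q\in Q_0$. For a suitable $t=O(\log n)$ we find that
$G\geq m-t$ outside a set of measure at most $1/n$. As $G\geq0$, this gives
$(1-1/n)(m-t)\leq\int G$. Hence $m\leq\sqrt{n/12}+O(\log n)$, and
$I(\Gamma')\leq m^2+4K^2\leq n/12+o(n)$. The claim is proved.
\smallskip

Let $\mu$ be the covering radius of $(\Lambda,\|\cdot\|)$. Proposition \ref{prop:cover}
(ii) and the claim give
\[ (1-\beta^2)\,4\mu^2\leq(1-3\varepsilon)n+o(n). \]
Since $\beta^2\leq\varepsilon$ and $1-3\varepsilon\leq(1-\varepsilon)(1-2\varepsilon)$,
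we get $4\mu^2\leq(1-\varepsilon)n$ for large $n$. The characteristic vectors form a coset
of $2\Lambda$, so one of them, say $c$, satisfies
\[ \Bigl\|c-\frac{\sqrt n}K(\xi_++\xi_-)\Bigr\|^2\leq(1-\varepsilon)n. \]
Then $0<c_\pm<2\sqrt n/K$ and $c_W^2\leq(1-\varepsilon)n$. Thus $c_\Pi^2>0$ and
\[ c^2\leq8n/K^2+(1-\varepsilon)n=(1-\varepsilon/2)n<n-2 \]
for large $n$. This contradicts \eqref{eq:wall}.
\end{proof}

\subsection{Lengths of characteristic vectors}
In the rest of this section we fix $R>1$ and assume that $\lambda\leq R$. The letters
$C,C_1,C_2,\ldots$ denote positive constants depending only on $R$, and $C$ may change
from line to line. Put
\[ \kappa=(\nu/n)^{1/4}. \]
By Proposition \ref{prop:short}, $\kappa$ is as small as we wish once $n$ is large enough
in terms of $R$. We assume from now on that $n$ is large in this sense. In particular
$\kappa\leq1$, and Lemma \ref{lem:basic} (iii) gives
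\begin{equation}\label{eq:absorb}
4/(R+3)\leq\nu\leq\kappa n.
\end{equation}
Fix $x\in\Lambda\setminus W$ with $|x|^2=\nu$. Recall that $x_+$ and $x_-$ are nonzero.

\begin{lemma}\label{lem:approx}
For every $p\in\Pi$ with $|p_\pm|\leq2\sqrt n$ there is $y\in2\Lambda$ such that
$|y-p|\leq C_1\kappa\sqrt n$.
\end{lemma}
\begin{proof}
Put $s=\kappa\sqrt n$. We have $|x_+|\leq\sqrt\nu=\kappa s\leq s$, so there is $k\geq0$
with $s\leq\lambda^k|x_+|\leq Rs$. Rounding $p_+/(\lambda^kx_+)$ toward zero, we find an
even integer $m$ such that
\[ |m\lambda^kx_+-p_+|\leq2Rs,\qquad |m|\leq2\sqrt n/s=2/\kappa. \]
The vector $g^kx-\lambda^kx_+\xi_+=\lambda^{-k}x_-\xi_-+g^kx_W$ has length at most
$\sqrt\nu$. Hence
\[ |mg^kx-p_+\xi_+|\leq2Rs+|m|\sqrt\nu\leq(2R+2)s. \]
Negative powers of $g$ approximate $p_-\xi_-$ in the same way. The sum of the two
vectors is the required $y$, with $C_1=4R+4$.
\end{proof}

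This lemma allows us to remove the restriction $c_\Pi^2>0$ from \eqref{eq:wall}, at a
small cost.

\begin{proposition}\label{prop:long}
Every characteristic vector $c\in\Lambda$ satisfies $|c|^2\geq n-C_2\kappa n$.
\end{proposition}
\begin{proof}
We may assume that $|c|\leq\sqrt n$. Put $t=C_1\kappa\sqrt n$. As $\kappa$ is small, we
have $2t\leq\sqrt n$. Apply Lemma \ref{lem:approx} to $p=2t(\xi_++\xi_-)-c_\Pi$, and put
$c'=c+y$. This is a characteristic vector, and
\[ |c'-2t(\xi_++\xi_-)-c_W|\leq t. \]
Thus $c'_\pm\geq t>0$ and $|c'|\leq|c|+4t$. The condition \eqref{eq:wall} gives
$|c'|^2\geq c'^2\geq n-2$. Therefore
\[ |c|^2\geq n-2-8t\sqrt n-16t^2\geq n-2-16C_1\kappa n, \]
and the assertion follows from \eqref{eq:absorb}.
\end{proof}

\subsection{Existence of unit vectors}
\noindent\textit{Proof of Theorem \textup{\ref{th:lattice}}.}
We begin with a reduction. The unit vectors of the definite lattice $\Lambda\cap W$ span a
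$g$-stable sublattice $\bZ^k$. So $\Lambda=\Lambda'\oplus\bZ^k$, where $\Lambda'$ is
$g$-stable and $\Lambda'\cap W$ has no unit vector. The least norm of a characteristic
vector of $\bZ^k$ is $k$. Hence \eqref{eq:wall} holds for $\Lambda$ if and only if it
holds for $\Lambda'$. We may thus replace $\Lambda$ by
\[ \Lambda=\Lambda'\oplus\bZ^4, \]
with $g$ acting trivially on $\bZ^4$, provided that the vector $e$ is found in $\Lambda'$.
The symbols $n$, $\nu$, $\kappa$ and $x$ now refer to this lattice. We have $n\geq d$, so
$n$ is large. By the minimality of $\nu$, the vector $x$ belongs to $\Lambda'$.
\smallskip

\textit{\textup{Claim 1:} There is a primitive vector $f\in\Lambda$ with $f^2=0$ such that
$\rho:=-f\cdot h$ satisfies $C^{-1}\leq\rho\leq C\sqrt\nu$.}

Choose $k,l\geq0$ such that $\lambda^k|x_+|$ and $\lambda^l|x_-|$ lie between $4\sqrt\nu$
and $4R\sqrt\nu$. For a suitable choice of signs, the vector
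$u=\pm g^kx\pm g^{-l}x\in\Lambda'$ satisfies
\[ u_+\geq3\sqrt\nu,\qquad u_-\leq-3\sqrt\nu,\qquad u_W^2\leq4\nu,\qquad
|u|\leq(8R+2)\sqrt\nu. \]
In particular $u^2<0$. Take $\sigma\in\bZ^4$ with $\sigma^2=-u^2$, and let $f$ be the
primitive vector proportional to $u+\sigma$ with $f\cdot h<0$. Then
$\rho\leq|u\cdot h|\leq|u|$. The lower bound for $\rho$ is Lemma \ref{lem:basic} (ii).
This proves Claim 1.
\smallskip

By \eqref{eq:absorb}, each of $1$, $\rho^2$ and $\rho^{-2}$ is at most $C\kappa n$. Write
\[ (f^\perp\cap\Lambda)/\bZ f=\bZ^N\oplus L, \]
where $L$ is a definite unimodular lattice without unit vectors, of rank $r=n-2-N$.
\smallskip

\textit{\textup{Claim 2:} We have $N\geq n/2$.}

By Proposition \ref{prop:shadow}, the lattice $\bZ^N\oplus L$ has a characteristic vector
of norm at most $N+5r/6=n-2-r/6$. One of its lifts \eqref{eq:lift}, say $c$, satisfies
$|c\cdot h|\leq\rho$. Then $|c|^2\leq n-r/6+2\rho^2$. Proposition \ref{prop:long} gives
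$r\leq C\kappa n$. Since $\kappa$ is small, Claim 2 follows.
\smallskip

Lift the standard basis of $\bZ^N$ to vectors $e_1,\ldots,e_N\in f^\perp\cap\Lambda$.
These vectors are orthonormal. After adding multiples of $f$ and changing signs, we may
assume that $t_i:=e_i\cdot h$ lies in $[0,\rho/2]$. Put $\Sigma=t_1+\cdots+t_N$.
\smallskip

\textit{\textup{Claim 3:} We have $\Sigma\leq C\sqrt\nu\,\kappa n$.}

Let $\Lambda_0$ be the orthogonal complement of $e_1,\ldots,e_N$ in $\Lambda$. It is
unimodular, it contains $f$, and $(f^\perp\cap\Lambda_0)/\bZ f\cong L$. The projection
$h_0=h-\sum t_ie_i$ of $h$ to $\Lambda_0\otimes\bR$ satisfies $f\cdot h_0=-\rho$ and
$h_0^2=-B$, where
\[ B=1+\sum t_i^2\leq1+\rho\Sigma/2. \]
A characteristic vector of $\Lambda_0$ has even product with $f$, and some vector of
$\Lambda_0$ has product $1$ with $f$. So there is a characteristic vector $c_0$ of
$\Lambda_0$ with $c_0\cdot f=-2$. It has the form
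\[ c_0=pf+(2/\rho)h_0+z, \]
where $p\in\bR$ and $z\in\Lambda_0\otimes\bR$ is orthogonal to $f$ and $h_0$. The space of
such vectors $z$ is identified with $L\otimes\bR$. Adding an element of
$2(f^\perp\cap\Lambda_0)$ to $c_0$ changes $z$ by an arbitrary element of $2L$.
By \eqref{eq:mu} we may therefore assume that $z^2\leq r$.

Put $T=-c_0\cdot h_0=p\rho+2B/\rho$. Adding a multiple of $2f$ to $c_0$, we may also assume
that $|T-\Sigma|\leq\rho$. Then
\[ c_0^2=z^2-4p-\frac{4B}{\rho^2}=z^2-\frac{4T}\rho+\frac{4B}{\rho^2}
\leq r+4+\frac4{\rho^2}-\frac{2\Sigma}\rho. \]
The vector $c=c_0+e_1+\cdots+e_N$ is characteristic in $\Lambda$, and
$c\cdot h=\Sigma-T$. Thus
\[ |c|^2\leq n+2+\frac4{\rho^2}+2\rho^2-\frac{2\Sigma}\rho. \]
Proposition \ref{prop:long} gives $\Sigma\leq C\rho\kappa n$, and Claim 3 follows from
Claim 1.
\smallskip

By Claims 2 and 3, at least $n/4$ of the indices $i$ satisfy $t_i\leq C_3\sqrt\nu\,\kappa$.
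The unit vectors of $\Lambda\cap W$ all lie in $\bZ^4$, so at most four of the $e_i$ belong
to $W$. Hence there is a set $J$ of $\lfloor\sqrt n\rfloor$ indices such that
\[ e_i\notin W\quad\text{and}\quad t_i\leq C_3\sqrt\nu\,\kappa\qquad(i\in J). \]
For $i\in J$, the definition of $\nu$ now gives
\[ \nu\leq|e_i|^2=1+2t_i^2\leq1+2C_3^2\kappa^2\nu. \]
As $\kappa$ is small, we conclude that $\nu\leq2$. Therefore $\kappa\leq(2/n)^{1/4}$, and
$t_i^2\leq C/\sqrt n$ for $i\in J$. In particular $\sum_{i\in J}t_i^2\leq C$.

Next put $s_i=e_i\cdot v$, $S=\sum_{i\in J}s_i^2$ and $y=\sum_{i\in J}s_ie_i$.
We have $y\cdot v=y^2=S$ and $|v|=1$, so
\[ S^2\leq|y|^2=S+2\Bigl(\sum_{i\in J}s_it_i\Bigr)^2\leq CS. \]
Thus $S\leq C$, and $s_i^2\leq C/\sqrt n$ for some $i\in J$. For $e=e_i$ we get
\[ |e_\Pi^2|=|s_i^2-t_i^2|\leq C/\sqrt n\leq C/\sqrt d, \]
and $e_\Pi^2\neq0$ by Lemma \ref{lem:basic} (i).

It remains to check that $e\in\Lambda'$. The component $e'$ of $e$ in $\Lambda'$ is nonzero
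because $e\notin W$. If $e\neq e'$ then $|e'|^2\leq|e|^2-1=2t_i^2$. For large $n$ this
contradicts Lemma \ref{lem:basic} (iii). The proof is complete. \qed

\section{Limits of Salem numbers}\label{sec:pisot}
We use Pisot's theorem \cite{Pi38} (see also \cite[Chapter I]{Sa63}): if $\theta>1$ and
$\zeta\neq0$ are real numbers such that
$\sum_{i\geq0}\dist(\zeta\theta^i,\bZ)^2<\infty$, then $\theta$ is a Pisot number.
The vector $e$ of Theorem \ref{th:lattice} provides a truncated form of this hypothesis.

\begin{lemma}\label{lem:pisot}
Let $R>1$ and $\varepsilon=1/(5(R+3))$. Let $g$ be a hyperbolic isometry of a unimodular
Lorentzian lattice with $\lambda\leq R$. Let $e$ be a unit vector such that
$\alpha:=e_+e_-$ is nonzero and $|\alpha|$ is sufficiently small in terms of $R$. Let $M$ be
the largest integer with $|\alpha|\lambda^M\leq\varepsilon$. Then
\[ 1-\lambda^{-2}\geq\frac\varepsilon{4R}\qquad\text{and}\qquad
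\sum_{j=M}^{2M}\dist\bigl(\alpha(\lambda^j+\lambda^{-j}),\bZ\bigr)^2\leq8. \]
\end{lemma}
\begin{proof}
We have $|\alpha|\lambda^M>\varepsilon/R$, so $\lambda^M$ and $M$ are large.
Put $w_j=g^je_W$, and note that $w_j^2=1-2\alpha$.

We first show that $e\cdot g^je=0$ for $0<j\leq M$. By \eqref{eq:orbit} this integer has
absolute value at most $1+4\varepsilon<2$. Suppose that it equals $\pm1$. Then
$y=e\mp g^je$ has norm $0$, and
\[ 0<|y_+y_-|=|\alpha(1\mp\lambda^j)(1\mp\lambda^{-j})|\leq4\varepsilon<1/(R+3). \]
This contradicts Lemma \ref{lem:basic} (ii).

It follows that $w_i\cdot w_j=\delta_{ij}-\alpha(\lambda^{i-j}+\lambda^{j-i})$ for
$|i-j|\leq M$. So the Gram matrix of $w_M,\ldots,w_{2M}$ is
\[ G=1-\alpha(pq^{\mathsf T}+qp^{\mathsf T}),\qquad\text{where }
p=(\lambda^i)_{i=0}^M,\quad q=(\lambda^{-i})_{i=0}^M. \]
Its eigenvalues are $1$ and $1-\alpha(M+1\pm D)$, where
$D=\sum_{i=0}^M\lambda^{M-2i}$ is the product of the Euclidean lengths of $p$ and $q$.
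The terms with $i\leq M/4$ show that $D\geq(M+1)\lambda^{M/2}/4\geq2(M+1)$.
Since $W$ is definite, $G$ is positive semidefinite. Hence $|\alpha|(D-M-1)\leq1$, and so
$|\alpha|D\leq2$. This has two consequences. First,
\[ 2\geq|\alpha|\lambda^M\,\frac{1-\lambda^{-2M-2}}{1-\lambda^{-2}}
\geq\frac{\varepsilon}{2R(1-\lambda^{-2})}, \]
which is the first assertion. Second, every eigenvalue of $G$ is at most $4$, and therefore
\[ \sum_{j=M}^{2M}(w_0\cdot w_j)^2\leq4w_0^2\leq8. \]
By \eqref{eq:orbit}, the number $\alpha(\lambda^j+\lambda^{-j})+w_0\cdot w_j$ is an
integer. This gives the second assertion.
\end{proof}

\begin{theorem}\label{th:limit}
Let $\cS_{\rm wall}$ be the set of spectral radii of the hyperbolic isometries of
unimodular Lorentzian lattices which satisfy \eqref{eq:wall}. Then every accumulation point
of $\cS_{\rm wall}$ in $\bR$ is a Pisot number.
\end{theorem}
\begin{proof}
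Let $\lambda_1,\lambda_2,\ldots$ be distinct elements of $\cS_{\rm wall}$ converging to
$\theta$, and let $R$ be an upper bound for them. There are only finitely many Salem
numbers of bounded size and bounded degree, so the degree of $\lambda_k$ tends to infinity.
For large $k$, Theorem \ref{th:lattice} gives a unit vector $e$ in the corresponding lattice
such that the numbers $\alpha_k=e_+e_-$ are nonzero and tend to $0$. Let $M_k$ be the
integer of Lemma \ref{lem:pisot}; it tends to infinity.

The first assertion of that lemma shows that $\theta>1$. Put
$\zeta_k=\alpha_k\lambda_k^{M_k}$. Since $\varepsilon/R<|\zeta_k|\leq\varepsilon$, we may
assume that $\zeta_k$ converges to some $\zeta\neq0$. The second assertion reads
\[ \sum_{i=0}^{M_k}\dist\bigl(\zeta_k\lambda_k^i+\alpha_k\lambda_k^{-M_k-i},\,\bZ\bigr)^2
\leq8. \]
Passing to the limit in each partial sum, we obtain
$\sum_{i\geq0}\dist(\zeta\theta^i,\bZ)^2\leq8$. Hence $\theta$ is a Pisot number.
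\end{proof}

\section{Diffeomorphisms of $4$-manifolds}\label{sec:diffeo}
Let $X$ be a closed, connected, oriented smooth $4$-manifold with $b^+(X)=1$.
Let $\Lambda$ be $H^2(X,\bZ)/\text{torsion}$, equipped with the negative of the
intersection form. It is a unimodular Lorentzian lattice of rank $n=b_2(X)$, and the
signature of $X$ is $2-n$. The characteristic vectors of $\Lambda$ are exactly the classes
$c_1(\fs)$ of the spin$^c$ structures $\fs$ on $X$. All products below are taken in
$\Lambda$.

\subsection{Wall crossing}
We recall what we need from Seiberg--Witten theory. Fix a Riemannian metric on $X$ and a
nonzero self-dual harmonic form, with class $\omega$. This class selects one of the two
components of the cone $\{x\in\Lambda\otimes\bR\mid x^2<0\}$.

Let $\fs$ be a spin$^c$ structure such that $c=c_1(\fs)$ satisfies $c^2<n-2$. The Dirac
operator has complex index $k=(n-2-c^2)/8\geq1$, and the Seiberg--Witten moduli space has
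expected dimension $b_1(X)+2(k-1)$. There are two chambers of perturbations, and for each
of them the invariant of $\fs$ is a linear form on $\bigwedge^*(H_1(X,\bZ)/\text{torsion})$.
Evaluate these two forms on a generator of the top exterior power, and reduce modulo $2$.
We denote the results by $\sw^+(\fs),\sw^-(\fs)\in\bZ/2\bZ$. If $b_1(X)=0$, they are the
usual two invariants modulo $2$. We label the chambers so that, when
$\pm c\cdot\omega>0$, small perturbations compute $\sw^\pm(\fs)$. The following properties
hold.
\begin{itemize}
\item[(SW1)] If an orientation-preserving diffeomorphism $\psi$ preserves the chosen
component of the cone, then $\sw^\pm(\psi^*\fs)=\sw^\pm(\fs)$.
\item[(SW2)] We have $\sw^+(\fs)+\sw^-(\fs)=1$.
\item[(SW3)] There is a constant $C_X$, independent of $\fs$, such that $\sw^\pm(\fs)=0$
whenever $\pm c\cdot\omega>C_X$.
\end{itemize}
The first is the naturality of the invariants. The second is the wall crossing formula, see
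\cite{KM94,LL95}; for arbitrary $b_1(X)$ we use the term of top degree in the formula of
Okonek and Teleman \cite{OT96}, which equals $\pm1$ as soon as $k\geq1$. The third follows
from the a priori estimate of \cite{KM94}. For perturbations of bounded size, that estimate
bounds the self-dual curvature of every solution independently of $\fs$. So it bounds
$|c\cdot\omega|$ whenever the moduli space is not empty.

\begin{proposition}\label{prop:wall}
Let $\varphi$ be an orientation-preserving diffeomorphism of $X$ with
$\lambda(\varphi)>1$, and let $g$ be the one of $\pm\varphi^*$ which is hyperbolic.
Then $g$ satisfies the condition \eqref{eq:wall}.
\end{proposition}
\begin{proof}
Suppose that $c=c_1(\fs)$ satisfies $c_+c_->0$ and $c^2<n-2$. The diffeomorphism
$\psi=\varphi^2$ acts on $\Lambda$ as $g^2$. It preserves each component of the cone, because
it preserves the ray through $\xi_+$. Put $\fs_j=(\psi^j)^*\fs$ for $j\in\bZ$. Then
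\[ c_1(\fs_j)\cdot\omega=\lambda^{2j}c_+(\xi_+\cdot\omega)
+\lambda^{-2j}c_-(\xi_-\cdot\omega)+g^{2j}c_W\cdot\omega, \]
and the last term is bounded. Since $\omega^2<0$, we have
$(\xi_+\cdot\omega)(\xi_-\cdot\omega)=\omega_+\omega_-<0$. So the first two terms have
opposite signs, and $c_1(\fs_j)\cdot\omega$ is unbounded both above and below.
By (SW3) there are $i$ and $j$ with $\sw^+(\fs_i)=0$ and $\sw^-(\fs_j)=0$.
Then (SW1) gives $\sw^+(\fs)=\sw^-(\fs)=0$, which contradicts (SW2).
\end{proof}

\subsection{Spectral radii}
\noindent\textit{Proof of Theorem \textup{\ref{th:main}}.}
Proposition \ref{prop:wall} shows that $\cS\subset\cS_{\rm wall}$. So the theorem follows
from Theorem \ref{th:limit}. \qed
\medskip

\noindent\textit{Proof of Corollary \textup{\ref{co:gap}}.}
By Siegel's theorem \cite{Si44}, the least Pisot number is $\theta_0$. Theorem
\ref{th:main} thus implies that $\cS\cap(1,t]$ is finite for every $t<\theta_0$.
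In particular $\lambda_0$ exists. On the other hand, for every $k\geq10$, McMullen
\cite{Mc07} realized a Coxeter element of the Weyl group of type $E_k$ by an automorphism
of a blowup of $\bC\bP^2$ at $k$ points. These surfaces have $b^+=1$, and the spectral radii
of these automorphisms increase to $\theta_0$. Hence $\theta_0$ is an accumulation point of
$\cS$. \qed

\end{document}
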